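\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newenvironment{pf}{\par\noindent\textbf{Proof.} }{\qed\par\medskip}
\begin{document}

\title[A universal pinching constant below $1/4$]{The Differentiable Sphere Theorem with a Universal Pinching Constant below $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The pinching problem asks how far the sectional curvature of a compact manifold can deviate from a positive constant before new manifolds appear. M.~Berger \cite{Berger1} and W.~Klingenberg \cite{Klingenberg} showed that, up to homeomorphism, the sphere is the only simply connected example with curvature in $(1,4]$. S.~Brendle and R.~Schoen \cite{BS1} obtained the same conclusion up to diffeomorphism, under a pointwise hypothesis, and they settled the borderline case in \cite{BS2}. At the ratio $4$ the projective spaces enter. We show that nothing else enters until the ratio exceeds $4$ by a definite amount, which is the same in all dimensions.

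\begin{theorem}
\label{main}
There exists $\varepsilon>0$, independent of $n$, with the following property. Every compact Riemannian manifold $M$ of dimension $n\geq4$ with sectional curvatures in $[1,4+\varepsilon]$ admits a locally symmetric metric of positive curvature. Thus $M$ is diffeomorphic to an isometric quotient of $S^n$, $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$, or the Cayley plane.
\end{theorem}

\begin{corollary}
If, in addition, $n$ is odd or the universal cover of $M$ is a homotopy sphere, then $M$ is diffeomorphic to a spherical space form. In particular, no exotic sphere of any dimension has a metric with curvature in $[1,4+\varepsilon]$.
\end{corollary}

The first result below $1/4$ is due to Berger \cite{Berger2}. It concerns even dimensions, its constant depends on $n$, and it identifies the sphere up to homeomorphism. U.~Abresch and W.~Meyer \cite{AM1}, \cite{AM2} found explicit constants independent of $n$. Their conclusion is homeomorphism to $S^n$ in odd dimensions, and a restriction on the cohomology ring in even dimensions. P.~Petersen and T.~Tao \cite{PT} proved Theorem \ref{main} for simply connected manifolds with a constant $\varepsilon(n)$, which comes from a compactness argument in each dimension. The theorem of \cite{BS1} has also been extended to other curvature conditions; see \cite{Brendle}, \cite{BT}, \cite{Ge}, \cite{NW}. These extensions rest on positive isotropic curvature, which is not implied by any pinching condition below $1/4$.

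As in all the results below $1/4$ just mentioned, our pinching hypothesis is global. We have not been able to prove the pointwise analogue of Theorem \ref{main}, and we do not obtain a numerical value for $\varepsilon$.

The issue is what happens as $n\to\infty$. The manifolds $S^n$, $\mathbb{CP}^{n/2}$, and $\mathbb{HP}^{n/4}$, scaled to have minimum curvature $1$, all have scalar curvature $n^2+O(n)$. We divide the proof according to whether $M$ shares this feature. In Section 2 we study weakly $1/4$-pinched curvature tensors with an almost vanishing complex sectional curvature. Some of them imitate the Cayley plane, and we control these by an asymptotic form of Hurwitz's theorem on composition algebras. In Section 3 we turn this information into two barriers for the Ricci flow, and obtain:

\begin{theorem}
\label{flow}
For each $\eta>0$ there exist $\varepsilon>0$ and $n_0$ with the following property. Let $(M,g_0)$ be compact, of dimension $n\geq n_0$, with sectional curvatures in $[1,4+\varepsilon]$. If the mean value of the scalar curvature is at least $(1+\eta)n^2$, then the normalized Ricci flow starting at $g_0$ converges to a metric of constant curvature.
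\end{theorem}

In the remaining case we let the dimension tend to infinity. In Section 4 we show that the resulting limit is the sphere or a projective space of a Hilbert space. The usual stability theorems depend on the dimension, so in Section 5 we construct the diffeomorphism directly, by iterating Kirszbraun's extension theorem. This gives:

\begin{theorem}
\label{rigidity}
There exist $\eta>0$, $\varepsilon>0$, and $n_0$ such that the conclusion of Theorem \ref{main} holds whenever $n\geq n_0$, the sectional curvatures lie in $[1,4+\varepsilon]$, and the mean value of the scalar curvature is at most $(1+\eta)n^2$.
\end{theorem}

Theorem \ref{main} is deduced from these two results at the end of Section 5.

\section{Pinched curvature tensors with an almost flat complex plane}

Throughout the paper, $C$ and $c$ are positive constants independent of $n$, and $\|\cdot\|$ is the supremum of a tensor on unit vectors. We use the conventions of \cite{BS1}. Thus $\owedge$ is the Kulkarni--Nomizu product, $I=\frac12\id\owedge\id$, and
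\[Q(R)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.\]
We write $\tr_n=\frac1n\tr$. For real matrices in this section, $|A|^2=\tr_n(A^TA)$, and $A\sim B$ means $|A-B|\to0$ along the sequence under consideration.

A \emph{unitary pair} consists of two vectors $z=(X+iX')/\sqrt2$ and $w=(Y+iY')/\sqrt2$ in $\mathbb C^n$ which are orthonormal for the Hermitian product. It is \emph{isotropic} if the real vectors $X,X',Y,Y'$ are orthonormal. For a curvature tensor $R$, put
\[u=R(z,w,\bar z,\bar w),\qquad \rho=\tfrac1n\big(\Ric(z,\bar z)+\Ric(w,\bar w)\big).\]
We call $u$ the complex sectional curvature. Theorem 3 of \cite{BS1} states that the normalized Ricci flow on a compact manifold with $u>0$ converges to a metric of constant curvature.

We extend any function $\psi$ of unitary pairs to linearly independent pairs, by applying the Gram--Schmidt process and multiplying by $|z\wedge w|^2$. Its Levi form is the Hermitian form $L_\psi(\xi)=\frac14(\nabla^2\psi(\xi,\xi)+\nabla^2\psi(i\xi,i\xi))$ on $\mathbb C^{2n}$. Put $\tilde L_\psi(\alpha,\beta)=L_\psi(\bar\beta,-\bar\alpha)$; this form has the same eigenvalues as $L_\psi$. For $L=L_u$ and $Z_{zw}=R(z,\cdot,\bar w,\cdot)$ we have
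\[L=\begin{bmatrix}Z_{ww}&-Z_{wz}\\-Z_{zw}&Z_{zz}\end{bmatrix},\qquad \tilde L=\begin{bmatrix}Z_{zz}^T&Z_{wz}^T\\Z_{zw}^T&Z_{ww}^T\end{bmatrix}.\]
The definition of $Q$ now gives
\begin{equation}
\label{Q}
Q(R)(z,w,\bar z,\bar w)=\sum_{p,q}|R(z,w,e_p,e_q)|^2+\tr(L\tilde L).
\end{equation}
This is the complex form of the computation in Section 2 of \cite{BS1}; compare \cite{NiWolfson}, \cite{Wilking}.

We call $R$ \emph{pinched} if its sectional curvatures lie in $[1,4]$. In this case Berger's inequality gives $\|R-\frac52I\|\leq2$ (see \cite{BK}, Section 6.1). Therefore the bilinear forms
\[P_X=\tfrac13(R-I)(X,\cdot,X,\cdot),\qquad J=J_{X,X'}=\tfrac12(R-\tfrac52I)(X,X',\cdot,\cdot)\]
satisfy $0\leq P_X\leq|X|^2$ and $\|J\|\leq|X||X'|\leq1$. It follows that the polynomials
\begin{align*}
D_1&=1-P_X(X',X'), & D_2&=P_X(Y,Y),\\
D_3&=1-J(Y,Y'), & D_4&=\tr_n(|Y|^2P_Y-P_YJ^TP_YJ)
\end{align*}
are nonnegative on unitary pairs. We write $D=D_R$ for their sum.

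Every complex two-plane has a basis $e_1+i\mu e_2$, $e_3+i\lambda e_4$ with $e_1,\dots,e_4$ orthonormal and $\lambda,\mu\in[0,1]$. If $R$ is pinched, then $4u\geq(1-\lambda\mu)^2+(\lambda-\mu)^2$, as in Section 4 of \cite{BS1}. So $u\geq0$, and a pair with $u=o(1)$ lies within $o(1)$ of an isotropic pair.

We will use the following consequence of Taylor's formula repeatedly. Suppose a nonnegative function has derivatives up to order three bounded by $C$ on a ball of fixed radius, and has value $o(1)$ at the center. Then its gradient there is $o(1)$ and its Hessian is at least $-o(1)$.

\begin{lemma}
\label{structure}
Consider a sequence of pinched tensors and isotropic pairs with $n\to\infty$, $u=o(1)$, and $\tr_n(L\tilde L)\leq o(1)$. Then:
\begin{itemize}
\item[(i)] $D_1$, $D_2$, and $D_3$ are $o(1)$.
\item[(ii)] $P_X^2\sim P_X$ and $P_Y^2\sim P_Y$. Each of $\tr_nP_X$, $\tr_nP_Y$, and $|P_YJP_Y|^2$ equals $(\rho-2)/6+o(1)$.
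\item[(iii)] $\tilde L\geq-o(1)$, and at least $n-4$ eigenvalues of $\tilde L$ are $\geq\frac12$.
\end{itemize}
\end{lemma}

\begin{pf}
Let $V$ be the span of $X,X',Y,Y'$, with the complex structure $jX=X'$, $jY=Y'$. We have
\[u=D_3+\tfrac34\big((P_X+P_{X'})(Y,Y)+(P_X+P_{X'})(Y',Y')\big).\]
So $D_2$ and $D_3$ are $o(1)$, for every unitary basis of the span of $z,w$. Since $P_v\geq0$, this gives $P_vv'=o(1)$ for all unit vectors $v,v'\in V$ with $v'\perp v,jv$. Hence $P_v(v',v')=h(v)\langle jv,v'\rangle^2+o(1)$ for all unit vectors in $V$. By symmetry in $v$ and $v'$, the function $h$ is constant up to $o(1)$. Polarization gives $J(Y,Y')=h+o(1)$, so $h=1+o(1)$. This proves (i).

From now on we restrict all bilinear forms to $V^\perp$, which changes normalized traces by $o(1)$. Define Hermitian matrices $Z_k$ by $Z_{zz}=Z_0+Z_3$, $Z_{ww}=Z_0-Z_3$, $Z_{zw}=Z_1+iZ_2$. Write
\[Z_0=1+3P_0-iE_0,\qquad Z_k=3P_k-iE_k\quad(k=1,2,3),\]
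with $P_k$ real symmetric and $E_k$ real skew. Then $P_0+P_3=\frac12(P_X+P_{X'})$ and $E_0+E_3=J$. A change of the unitary basis $z,w$ rotates the triples $(P_1,P_2,P_3)$ and $(E_1,E_2,E_3)$, and every rotation occurs. For $\nu\in S^2$ put $P(\nu)=P_0+\sum\nu_kP_k$ and $E(\nu)=E_0+\sum\nu_kE_k$. Then $0\leq P(\nu)\leq1$.

If a bounded tensor $U$ has nonnegative sectional curvature and $U(v,v',v,v')=o(1)$, the second variation gives
\[U(v',\alpha,v',\alpha)+U(v,\beta,v,\beta)+2U(v,\alpha,v',\beta)-4U(v,\beta,v',\alpha)\geq-o(1)\]
for $|\alpha|,|\beta|\leq1$. Take $U=4I-R$, and add the inequalities for $(v,v')=(X,X')$ and $(X',-X)$. Since the unitary basis is arbitrary, we get
\begin{equation}
\label{upper}
\pm iE(\nu)\leq1-P(\nu)+o(1).
\end{equation}
Next take $U=R-I$, and add the inequalities for $(X,Y)$ and $(X',Y')$. This gives
\[(P_0-P_3)(\alpha,\alpha)+(P_0+P_3)(\beta,\beta)-2(P_1-E_2)(\alpha,\beta)\geq-o(1).\]
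The substitution $(\alpha,\beta)\mapsto(\beta,-\alpha)$ yields a second almost nonnegative quadratic form. Taking the sum of the two forms, and the trace of their product, we obtain
\begin{equation}
\label{lower}
\pm iE_2\leq P_0+o(1),\qquad |P_0|^2-|P_1|^2-|P_3|^2+|E_2|^2\geq-o(1).
\end{equation}
The same holds after a cyclic permutation of $1,2,3$.

Let $p=\tr_nP_0$, $x=|P_0|^2$, $y=\sum_{k=1}^3|P_k|^2$, and $e=\sum_{k=1}^3|E_k|^2$. Put
\begin{align*}
m_1&=p-x-y/3, & m_2&=x-y/3,\\
m_3&=1-2p+x+y/3-|E_0|^2-e/3, & m_4&=3x-2y+e.
\end{align*}
The first three numbers are the averages over $S^2$ of
\begin{equation}
\label{three}
\tr_n\big(P(\nu)-P(\nu)^2\big),\quad \tr_n\big(P(\nu)P(-\nu)\big),\quad |1-P(\nu)|^2-|E(\nu)|^2.
\end{equation}
These functions, and also $m_4$, are at least $-o(1)$ by (\ref{upper}) and (\ref{lower}). On the other hand,
\begin{align*}
\tfrac12\tr_n(L\tilde L)+o(1)&=1+6p+9x-9y-|E_0|^2+e\\
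&=8m_1+12m_2+m_3+\tfrac43m_4.
\end{align*}
Hence the quadratic polynomials (\ref{three}) tend to zero uniformly on $S^2$. In particular, $P(\nu)^2\sim P(\nu)$ and $P(\nu)P(-\nu)\sim0$.

It follows that $N_\nu=P(\nu)-P(-\nu)$ satisfies $N_\nu^2\sim2P_0$ and $N_\nu^3\sim N_\nu$. Therefore $P_1P_3\sim-P_3P_1$ and $P_3\sim4P_3P_1^2\sim-4P_1P_3P_1$. Taking traces gives $\tr_nP_3=o(1)$. Put $A=P_0+P_3$ and $B=P_0-P_3$. Since
\[\tfrac12(|P_X|^2+|P_{X'}|^2)\leq\tr_nA=|A|^2+o(1),\]
we have $P_X\sim A$. Likewise $P_Y\sim B$. Both have normalized trace $p+o(1)$, and $\rho=2+6p+o(1)$.

By (\ref{upper}) and (\ref{three}), we have $JA\sim0$, $JJ^T\sim1-A$, and $B(E_0-E_3)\sim0$. By (\ref{lower}), we have $E_3(1-A-B)\sim0$. Thus $BJ(1-A-B)\sim0$, and so $BJB\sim BJ$. As $|BJ|^2=\tr_nB+o(1)$, this proves (ii).

Finally, $L\geq-o(1)$ because $u\geq0$. On $(V^\perp\otimes\mathbb C)^2$, the inequalities (\ref{lower}) give
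\[L+\tilde L=2\Big(1+3P_0+\sum_{k=1}^3\sigma_k\otimes iE_k\Big)\geq2-o(1),\]
where $\sigma_k$ are the Pauli matrices. The two summands on the left have the same $2(n-4)$ eigenvalues on this space. This implies (iii).
\end{pf}

The value $\rho=2$ corresponds to the complex and quaternionic projective spaces. To treat larger values of $\rho$, we need an asymptotic version of Hurwitz's theorem. Its proof uses the familiar fact that fourfold products vanish in an anti-associative algebra.

\begin{lemma}
\label{hurwitz}
There exist $c_0>0$ and $k_0$ such that the following holds for $k\geq k_0$. If $\mu$ is a trilinear form on $\mathbb R^k$, skew in its last two arguments, with $\|\mu\|\leq1$, then $\sum\mu_{pqr}^2\leq(1-c_0)k^2$.
\end{lemma}

\begin{pf}
Otherwise there is a sequence with $k\to\infty$ and $\sum\mu_{pqr}^2=(1-o(1))k^2$. Write $\mu(a,y,y')=\langle J_ay,y'\rangle$. Let $a,b,c,d,y$ be independent centered Gaussian vectors with covariance $1/k$, and let $\approx$ denote equality up to $o(1)$ in $L^2$.

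Since $0\leq-J_a^2\leq|a|^2$ and $\E|J_ay|^2\to1$, we have $J_a^2y\approx-y$. Applying this to $(a\pm b)/\sqrt2$ gives $J_aJ_by\approx-J_bJ_ay$. We can fix a unit vector $y_0$ such that $J_aJ_by_0\approx-J_bJ_ay_0$ and $\E|J_by_0|^2\to1$. The contraction $b\mapsto J_by_0$ then has an orthogonal polar factor $U$ with $Ub\approx J_by_0$. The product $ab=U^{-1}J_aUb$ satisfies
\[|ab|\leq|a||b|,\qquad ab\approx-ba,\qquad a(bc)\approx-b(ac).\]

Such multilinear relations remain true for any independent random vectors whose second moment matrices are at most $1/k$. The product of two such vectors has the same property, because $(a,b)\mapsto\langle ab,v\rangle$ has operator norm at most $|v|$. Hence $(ab)c\approx-c(ab)\approx a(cb)\approx-a(bc)$. Consequently,
\begin{align*}
((ab)c)d&\approx-(ab)(cd)\approx a(b(cd)),\\
((ab)c)d&\approx-(a(bc))d\approx a((bc)d)\approx-a(b(cd)).
\end{align*}
Thus $a(b(cd))\approx0$. However, $x\mapsto|x|^2-\E|ax|^2$ is a nonnegative quadratic form of trace $o(k)$. Using this three times gives $\E|a(b(cd))|^2\to1$, a contradiction.
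\end{pf}

\begin{lemma}
\label{rank}
Consider a sequence of pinched tensors and isotropic pairs with $n\to\infty$ which satisfies (i) and (ii) of Lemma \ref{structure}. Then $D=o(1)$ and $L_D\geq-o(1)$. If $\tr_nP_X\geq\eta>0$, then for large $n$ the form $L_D$ has at least $(1+c)n$ eigenvalues $\geq c$, where $c=c(\eta)>0$.
\end{lemma}

\begin{pf}
The first statement is immediate. Let $F\subset V^\perp$ be spanned by the eigenvectors of $P_X|_{V^\perp}$ with eigenvalue $\geq\frac12$. Let $F^\perp$ be its complement in $V^\perp$, and let $k=\dim F$. By (ii), $k\geq\eta n-o(n)$, and there is a $k$-dimensional subspace $F'$ whose orthogonal projection is $\sim P_Y$. The quadratic form
\[q(a)=\tr_n(|a|^2P_Y-P_YJ_{X,a}^TP_YJ_{X,a})\]
satisfies $0\leq q(a)\leq|a|^2$. Apply Lemma \ref{hurwitz} to $J_{X,a}(y,y')$ on $F\times F'\times F'$. It shows that the trace of $q$ on $F$ is at least $c_0k^2/n-o(n)$. Hence $q\geq c$ on a subspace $G\subset F$ of dimension at least $cn$.

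Keep $X$ fixed, and vary $(X',Y,Y')$ in a unit direction $(a,b,b')\in(V^\perp)^3$. The Hessians $H_j$ of the $D_j$ are bounded and at least $-o(1)$. Since the gradients are $o(1)$, we may compute the Hessians along any curve of orthonormal frames with bounded acceleration. Up to $o(1)$, this gives
\begin{align*}
H_1(a,b,b')&=2|a|^2-2P_X(a,a), & H_2(a,b,b')&=2P_X(b,b),\\
H_3(0,0,b')&=|b'|^2, & H_4(a,0,b')&=2q(a).
\end{align*}
Suppose that $a=a_1+a_2\in G\oplus F^\perp$ and $b\in F$, and put $h=|\sum_jH_j(a,b,b')|^{1/2}$. Up to $o(1)$, and with constants depending on $\eta$, the forms $H_1$ and $H_2$ give $|a_2|+|b|\leq Ch$. Then $H_4$ gives $|a_1|\leq Ch$, and finally $H_3$ gives $|b'|\leq Ch$. So $\nabla^2D\geq c$ on a real subspace of dimension $2(n-4)+\dim G$. Since $L_D\geq\frac14\nabla^2D-o(1)$, the assertion follows.
\end{pf}

\begin{proposition}
\label{algebra}
For each $\eta>0$ there exists $\gamma\in(0,1)$ such that, for each $\theta>0$, there exist $\sigma(\theta)>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $(\bar R,\bar D)$ be a convex combination of pairs $(R,D_R)$ with $R$ pinched. Form $u,\rho,L$ from $\bar R$. At any unitary pair with $u\leq\sigma(\theta)$ and $\tr_n(L\tilde L)\leq\sigma(\theta)$, we have
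\[\bar D\leq\theta/2,\qquad 2\tr_n(\tilde LL_{\bar D})\geq\gamma(\rho-2-\eta).\]
\end{proposition}

\begin{pf}
It suffices to verify the inequalities eventually along every sequence with $n\to\infty$ and $\sigma\to0$. Moving the pairs by $o(1)$, we may assume that they are isotropic. Then Lemma \ref{structure} applies to $\bar R$. Let $\E$ denote the mean over the convex combination, and let bars refer to $\bar R$. The functions $D_1,D_2,D_3$ are affine in $R$, so their means are $o(1)$. Moreover,
\begin{align*}
\E|P_X-\bar P_X|^2&\leq\tr_n\bar P_X-|\bar P_X|^2=o(1),\\
\E|\bar P_Y(J-\bar J)\bar P_Y|^2&\leq\tr_n\bar P_Y-|\bar P_Y\bar J\bar P_Y|^2=o(1).
\end{align*}
The first estimate also holds for $X'$, $Y$, and $Y'$. Thus Lemma \ref{rank} applies to all terms of the combination outside a set of weight $o(1)$. Hence $\bar D=o(1)$ and $\tr_n(\tilde LL_{\bar D})\geq-o(1)$. This suffices if $\rho\leq2+\eta/2$.

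If $\rho\geq2+\eta/2$, the large eigenspaces of $\tilde L$ and $L_D$ provided by Lemmas \ref{structure} and \ref{rank} intersect in dimension at least $cn-4$. Both forms are at least $-o(1)$, so $\tr_n(\tilde LL_{\bar D})\geq c(\eta)$. Since $\rho\leq8$, any sufficiently small $\gamma=\gamma(\eta)$ will do.
\end{pf}

\section{The Ricci flow converges unless the scalar curvature is almost minimal}

In this section, $(M,g_0)$ is compact with sectional curvatures in $[1,4+\varepsilon]$, and $g(t)$, $t\in[0,T)$, is its maximal Ricci flow. We use evolving orthonormal frames as in \cite{Hamilton}, so that $\Box R=Q(R)$, where $\Box=\partial_t-\Delta$. Put $s=nt$. Since $\|Q(R)\|\leq5n\|R\|^2$, the flow exists and satisfies $\|R\|\leq C$ for $s\leq1/C$.

The tensor $R_0=I+\frac3{3+\varepsilon}(R_{g_0}-I)$ is pinched. Let $(\bar R,\bar D)$ solve $\Box\bar R=0$ and $\Box\bar D=0$ with initial values $(R_0,D_{R_0})$. Here we regard a polynomial as a sum of tensors. By the maximum principle (\cite{Hamilton}, Theorem 4.3), $(\bar R,\bar D)$ is everywhere a convex combination as in Proposition \ref{algebra}. Furthermore,
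\begin{equation}
\label{close}
\|R-\bar R\|\leq C(\varepsilon+s)\qquad\text{for }s\leq1/C.
\end{equation}
The next result is a quantitative substitute for the strong maximum principle used in \cite{BS2}.

\begin{proposition}
\label{short}
Given $\eta\in(0,1)$, there exist $\tau,\beta,\varepsilon\in(0,\eta^2]$ and $n_0$ such that, for $n\geq n_0$, we have $u\geq\beta(\rho-2-4\eta)$ for all unitary pairs at time $\tau/n$.
\end{proposition}

\begin{pf}
Take $\gamma$ from Proposition \ref{algebra}. We choose, in this order, a small $\tau$, the number $\theta=\gamma\eta\tau$, a small $s_0<\tau$, the number $\kappa=s_0^2$, and $\varepsilon\leq\kappa\theta/C$. Let $\chi(s)=\min\{s/s_0,1\}$ and
\[\psi=\chi(s)(\bar D-\theta)-\theta+\gamma s(\rho-2-2\eta).\]
Initially $u\geq-C\varepsilon>\kappa\psi$. We claim that $u>\kappa\psi$ for all $s\leq\tau$.

Consider a first point of equality. There $L\geq\kappa L_\psi$, so that $\tr((L-\kappa L_\psi)(\tilde L-\kappa\tilde L_\psi))\geq0$. Moreover, $\Box u\leq\kappa\Box\psi$, where the time derivative is taken from the left. By (\ref{Q}),
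\begin{align*}
2\kappa\tr_n(\tilde LL_\psi)-C\kappa^2&\leq\tr_n(L\tilde L)\\
&\leq\kappa\big[\chi'(\bar D-\theta)+\gamma(\rho-2-2\eta)+C\tau\big].
\end{align*}
Also $\|L_\psi-\chi L_{\bar D}\|\leq C\tau$. We now use (\ref{close}) to replace $u,\rho,L$ by the corresponding quantities for $\bar R$. These satisfy $u\leq C(s+s_0)$, $\tr_n(L\tilde L)\leq C(s+s_0)$, and
\begin{equation}
\label{touch}
2\chi\tr_n(\tilde LL_{\bar D})\leq\chi'(\bar D-\theta)+\gamma(\rho-2-2\eta)+C\tau.
\end{equation}

If $s>s_0$, then $\chi=1$ and $\chi'=0$. In this case (\ref{touch}) contradicts Proposition \ref{algebra}, provided $C\tau<\min\{\gamma\eta,\sigma(1)\}$. If $s\leq s_0$ and $Cs_0\leq\sigma(\theta)$, then $\bar D\leq\theta/2$. In this case (\ref{touch}) gives $\theta/s_0\leq C$, which is false for small $s_0$. This proves the claim. At $s=\tau$ we obtain the assertion with $\beta=\kappa\gamma\tau$.
\end{pf}

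To continue, we use the transformation $\ell_{a,b}(S)=S+b\,\Ric_0\owedge\id+\frac an\scal\,\id\owedge\id$ of C.~B\"ohm and B.~Wilking. Following Brendle \cite{Brendle}, we take $2a=2b+(n-2)b^2$. For this choice, Theorem 2 of \cite{BW} reads
\begin{equation}
\label{BW}
\begin{split}
\ell_{a,b}^{-1}Q(\ell_{a,b}S)={}&Q(S)+2a\,\Ric\owedge\Ric+2b^2\,\Ric_0^2\owedge\id\\
&+\frac{b^2(2-4b-n(n-2)b^2)}{n(1+2(n-1)a)}\tr(\Ric_0^2)\,\id\owedge\id,
\end{split}
\end{equation}
where $\Ric$ and its trace-free part $\Ric_0$ are those of $S$. The last coefficient is nonnegative for $0\leq b\leq1/n$.

\begin{proposition}
\label{long}
Given $\Lambda>1$, there exist $\varepsilon>0$ and $n_0$ such that the following holds for $n\geq n_0$. If $2nT\leq1-1/\Lambda$, then the normalized flow converges to a metric of constant curvature.
\end{proposition}

\begin{pf}
Apply Proposition \ref{short} with a small $\eta=\eta(\Lambda)$, assume $n\geq1/\eta$, and move the origin of time to $\tau/n$. With constants $C_1,C_2$ to be fixed, define
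\begin{gather*}
\lambda_0=(1-C_1\eta)n,\qquad \lambda=\frac{\lambda_0}{1-2\lambda_0t},\qquad k=C_2\beta\eta\,(\lambda/\lambda_0)^6,\\
b=\frac\beta n-4\int_0^tk,\qquad h=2a\lambda+k.
\end{gather*}
By hypothesis, $\lambda\leq\Lambda\lambda_0$ as long as the flow exists. Recall that $\beta\leq\eta^2$. For small $\eta$ we therefore have
\begin{equation}
\label{parameters}
\frac\beta{2n}\leq b\leq\frac\beta n,\qquad 32k\leq\lambda,\qquad nh^2<k\lambda.
\end{equation}
Let $S=\ell_{a,b}^{-1}R$. In this proof, $\Ric$ and $\scal$ refer to $S$. Thus $R=S+A\owedge\id$ with $A=b\,\Ric+\frac{a-b}n\scal\,\id$. We claim that, at all times,
\begin{itemize}
\item[(a)] $W=S+hI$ has positive complex sectional curvature;
\item[(b)] $N=\Ric-\lambda\,\id$ is positive definite.
\end{itemize}
At $t=0$ we have $\|\Ric-\Ric(R)\|\leq C\beta n$ and $\|A-\frac\beta n\Ric(R)\|\leq C\beta^2$. By (\ref{close}), (b) holds initially if $C_1$ is a large absolute constant. By Proposition \ref{short}, the complex sectional curvature of $S$ is initially at least $-2\beta-C\beta\eta$. So (a) holds initially if $C_2$ is a large absolute constant.

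Suppose that (a) or (b) fails for a first time. The tensor $\Box S$ is the sum of (\ref{BW}) and
\[-\ell_{a,b}^{-1}\dot\ell_{a,b}S=\delta\big((1-\vartheta)\Ric+\vartheta\,\Ric_0\big)\owedge\id,\]
where $\delta=\frac{4k}{1+(n-2)b}$ and $\vartheta=\frac{2a}{1+2(n-1)a}\leq3b$. We have $\delta(1-\vartheta)\geq3k$ and
\[\delta\vartheta\,\Ric_0+2b^2\Ric_0^2\geq-2\delta^2\geq-k\lambda\geq-k\,\Ric.\]
Consequently,
\begin{equation}
\label{S}
\Box S=Q(S)+2a\,\Ric\owedge\Ric+2k\,\Ric\owedge\id+B\owedge\id,\qquad B\geq0.
\end{equation}
Since $Q(W)=Q(S)+2h\,\Ric\owedge\id+2(n-1)h^2I$ and $\dot\lambda=2\lambda^2$, this gives
\[\Box W=Q(W)+2a\,N\owedge N+B\owedge\id+\big(\dot k+2\dot a\lambda-2(n-1)h^2\big)I.\]
The last coefficient is positive by (\ref{parameters}), because $\dot k=12k\lambda$ and $\dot a\geq-5k$. At a unitary pair where $W$ vanishes, its Levi form is nonnegative, so $Q(W)\geq0$ there by (\ref{Q}). Then $\Box W>0$ at this pair, which is impossible.

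Hence $N$ has a unit null vector $v$. The sectional curvatures of $S$ are at least $-h$, so
\[\Ric(Q(S))(v,v)=2\sum_{p,q}S(v,e_p,v,e_q)\Ric_{pq}\geq2\lambda^2-2h\tr N.\]
Taking the trace of (\ref{S}), we find
\[\Box N(v,v)\geq(4a\lambda+2k-2h)\tr N+4a(n-1)\lambda^2>0.\]
This is impossible as well, and the claim follows.

By (a) and (b), the complex sectional curvature of $R$ is at least $\frac{2(a-b)}n\scal-h$. It is therefore at least $c_1\,\scal(R)-c_2$ up to the singular time, with positive constants $c_1,c_2$ that may depend on $n$. We now rescale at points of maximal curvature. By Perelman's noncollapsing theorem \cite{Perelman}, we obtain a complete nonflat limit flow of bounded curvature with $u\geq c_1\,\scal(R)$. Its scalar curvature is positive by the strong maximum principle. Theorem 7.4 of \cite{BS3} states that a complete manifold with these properties is compact. Hence $g(t)$ has positive complex sectional curvature for some $t$, and Theorem 3 of \cite{BS1} applies.
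\end{pf}

It remains to relate $T$ to the mean value $\overline{\scal}$ of the scalar curvature of $g_0$. The next estimate uses the Bianchi identity in the spirit of \cite{DT}.

\begin{lemma}
\label{schur}
Let $f$ be a smooth positive probability density on $(M,g_0)$, and let $\mathcal I_0=\int|\nabla\log f|^2f$. If $\varepsilon\leq1$, then
\[\Big|\overline{\scal}-\int\scal\,f\Big|\leq C\big(n\sqrt{\mathcal I_0}+\mathcal I_0\big).\]
\end{lemma}

\begin{pf}
Evolve $f$ by the heat equation of the fixed metric $g_0$. Put $\mathcal I=\int|\nabla\log f|^2f$ and $\mathcal H=\int\tr((\nabla^2\log f)^2)f$. Bochner's formula gives $\mathcal I'\leq-2\mathcal H-2(n-1)\mathcal I$. Hence $\int_0^\infty\mathcal I\,dt\leq\mathcal I_0/n$ and $\int_0^\infty e^{nt}\mathcal H\,dt\leq\mathcal I_0$. The second bound implies $\int_0^\infty\mathcal H^{1/2}dt\leq\sqrt{\mathcal I_0/n}$. By the contracted Bianchi identity,
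\[\Big|\frac d{dt}\int\scal\,f\Big|=2\Big|\int\Ric_{pq}\nabla_p\nabla_qf\Big|\leq Cn^{3/2}\mathcal H^{1/2}+Cn\,\mathcal I.\]
Integration over $t\in[0,\infty)$ completes the proof.
\end{pf}

We can now prove Theorem \ref{flow}. Perelman's invariant $\lambda=\min_f\int(|\nabla\log f|^2+\scal)f$ satisfies $\lambda'\geq\frac2n\lambda^2$ along the Ricci flow (\cite{Perelman}, Sections 1 and 2). Thus $\lambda(g_0)\leq n/(2T)$. If the normalized flow does not converge to constant curvature, Proposition \ref{long} gives $\lambda(g_0)\leq n^2\Lambda/(\Lambda-1)$. Since $\scal\geq n(n-1)$, the minimizing density has $\mathcal I_0\leq n^2/(\Lambda-1)+n$. If $\Lambda$ and $n$ are large in terms of $\eta$, Lemma \ref{schur} yields $\overline{\scal}<(1+\eta)n^2$. This proves Theorem \ref{flow}.

\section{The limit as the dimension tends to infinity}

Suppose that Theorem \ref{rigidity} is false. Then there are counterexamples $M_i/\Gamma_i$, with $M_i$ simply connected, such that $n=n_i\to\infty$, the sectional curvatures lie in $[1,4+o(1)]$, and $\overline{\scal}\leq(1+o(1))n^2$.

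There is a constant $\delta<1/4$, independent of $n$, such that the injectivity radius of a compact simply connected $\delta$-pinched manifold is at least $\pi/\sqrt{\max K}$. This is due to Klingenberg in even dimensions and to Abresch and Meyer \cite{AM1} in general. Hence the injectivity radius of $M_i$ is at least $\pi/2-o(1)$.

\begin{lemma}
\label{concentration}
For fixed $\delta>0$, the set $\{x\in M_i:|d(p,x)-\pi/2|>\delta\}$ has volume $o(\mathrm{vol}\,M_i)$, uniformly in $p$.
\end{lemma}

\begin{pf}
Let $r=\pi/2-\delta/2$, and let $v(r)$ be the volume of a ball of radius $r$ in $S^n$. The Liouville measure is invariant under the geodesic flow. So there is a point $q$ such that $\int_0^r(\Ric(\dot\gamma,\dot\gamma)-n+1)=o(n)$ for at least half of the geodesics $\gamma$ issuing from $q$.

Along such a geodesic, let $U=\cot t-\nabla^2d_q$ on $\dot\gamma^\perp$. Hessian comparison gives $0\leq U\leq C(\delta)$ for $t\leq r$. The Riccati equation gives
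\[(\tr U)'\leq\Ric(\dot\gamma,\dot\gamma)-n+1+C(\delta)\tr U.\]
Hence $\tr U=o(n)$, and $\mathrm{vol}\,M_i\geq e^{-o(n)}v(r)$. By Bishop's inequality, the set in question has volume at most $2v(\pi/2-\delta)\leq e^{-c(\delta)n}v(r)$.
\end{pf}

Fix a nonprincipal ultrafilter. From now on, all limits are taken along it. Let $M_\infty$ be the ultralimit of the $M_i$. Its points are sequences $p=(p_i)$, modulo those at limiting distance zero. Similarly, bounded sequences in $T_{p_i}M_i$ define a Hilbert space $H_p$; different representatives of $p$ are compared by parallel transport. Note that a limit relation which holds for every sequence of points holds uniformly.

Since $\|R\|\leq C$, geodesics and parallel transport along them depend on the initial data in a uniformly Lipschitz way. They therefore pass to the limit. By a geodesic of $M_\infty$ we mean a curve $t\mapsto\exp_p(tv)$ with $v\in H_p$ and $|v|=1$. The comparison theorems of Rauch and Toponogov do not involve the dimension, and they give the first three of the following properties. The last follows from Lemma \ref{concentration} by a diagonal argument.
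\begin{itemize}
\item[(A)] Any two points are joined by a minimizing geodesic, and geodesics minimize up to length $\pi/2$. The map $\exp_p$ is injective on the open ball of radius $\pi/2$, and is $(1+Cs^2)$-bi-Lipschitz on the ball of radius $s\leq\frac12$. The first variation formula holds for distances in $(0,\pi/2)$.
\item[(B)] Along geodesics, $\phi=\cos d_q$ satisfies $\phi''+\phi\geq0$ weakly. For unit vectors $v,w$ and $s,t\in[0,\pi/2]$,
\[\cos d(\exp_psv,\exp_ptw)\geq\cos s\cos t+\sin s\sin t\,\langle v,w\rangle.\]
\item[(C)] Along geodesics, $\psi=\cos(2\min\{d_q,\pi/2\})$ satisfies $\psi''+4\psi\leq0$ weakly.
\item[(D)] For every separable subset of $M_\infty$, there is a point at distance $\pi/2$ from all its points.
\end{itemize}
For a unit vector $v\in H_p$, put $e_p(v)=\exp_p(\frac\pi2v)$. By (B), $e_p$ is $1$-Lipschitz on the unit sphere. The arguments below are modelled on the rigidity theorems of Berger \cite{Berger1} and of Gromoll and Grove \cite{GG}. Property (D) takes the place of local compactness.

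\begin{lemma}
\label{lift}
Suppose that a geodesic $\gamma:\mathbb R\to M_\infty$ has constant distance $\pi/2$ from $x$, and that $\gamma(0)=e_x(u)$. Then there is a unit vector $w\perp u$ with $\gamma(t)=e_x(\cos t\,u+\sin t\,w)$ for all $t$.
\end{lemma}

\begin{pf}
Let $\sigma(s)=\exp_x(su)$. By (B), $\sigma$ meets $\gamma$ orthogonally. For $|t|\leq\pi/4$ and $0\leq s\leq\pi/2$, the two parts of (B) give opposite inequalities, so that
\[\cos d(\sigma(s),\gamma(t))=\sin s\cos t.\]
By the first variation formula, the angle between $\dot\sigma(s)$ and the direction to $\gamma(t)$ tends to $|t|$ as $s\to0$. Transporting these directions to $x$, we solve the equations $e_x(u_t)=\gamma(t)$ and $\angle(u,u_t)=|t|$ with arbitrarily small error. Minimizing the error in each $T_{x_i}M_i$ gives an exact solution $u_t$.

For $t,t'\in(0,\pi/4]$, any such solutions satisfy $\angle(u_{-t},u_{t'})\geq t+t'$, since $e_x$ is $1$-Lipschitz. Hence the solutions are unique and form an arc of a great circle. We repeat the argument at the ends of this arc. By uniqueness, the new arcs continue the same great circle.
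\end{pf}

\begin{lemma}
\label{dichotomy}
Either all geodesics of $M_\infty$ minimize up to length $\pi$, or all geodesics have period $\pi$.
\end{lemma}

\begin{pf}
Given two geodesics starting at $p$, use (D) to choose $x$ at distance $\pi/2$ from both, and write $p=e_x(u)$. By Lemma \ref{lift}, both reach $e_x(-u)$ at time $\pi$. So all geodesics from $p$ reach the same point $p^*$ at time $\pi$.

Let $l=d(p,p^*)$. A minimizing geodesic from $p$ to $p^*$ satisfies $\gamma(l)=\gamma(\pi)$. If $0<l<\pi$, this contradicts (A) at the midpoint of the loop. Thus $l\in\{0,\pi\}$, and $l$ depends continuously on $p$.
\end{pf}

In the next two lemmas we assume the second alternative. Then $M_\infty$ has diameter $\pi/2$. Fix any $p$, and write $H=H_p$ and $e=e_p$. For $v\neq0$, let $F_v\subset H$ be the cone over $e^{-1}(e(v/|v|))$. We call these sets \emph{fibers}.

\begin{lemma}
\label{fibers}
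Each $F_v$ is a closed linear subspace. If $\Pi_v$ is the orthogonal projection onto it, then $\cos d(e(v),e(w))=|\Pi_vw|$ for all unit vectors $v,w$.
\end{lemma}

\begin{pf}
The cone $F_v$ is closed, and it is symmetric because $e(-v)=e(v)$. Let $v,v'$ be independent unit vectors with $e(v)=e(v')=q$. For small $s$, consider the short geodesic from $\exp_p(sv)$ to $\exp_p(sv')$. The function $\cos2d_p+\cos2d_q$ vanishes at its ends, so it is nonnegative in between by (C). Hence the midpoint $\exp_p(w_s)$ satisfies $d_p+d_q=\pi/2$. By (B), a minimizing broken geodesic has no corner, so $w_s\in F_v$. By (A), $w_s/s\to(v+v')/2$ as $s\to0$. Thus $F_v$ is closed under taking bisectors, and is therefore a subspace.

The inequality $\cos d(e(v),e(w))\geq|\Pi_vw|$ holds because $e$ is $1$-Lipschitz. If $e(v)\neq e(w)$, these two points divide a closed geodesic into two arcs of length less than $\pi$. By (B), $\cos d_p\leq0$ on both arcs, so $d_p=\pi/2$ there. Lifting the geodesic through $w$ by Lemma \ref{lift} gives the reverse inequality.
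\end{pf}

The following is a Hilbert space version of the classical description of Hopf fibrations by isoclinic subspaces (cf. \cite{Wolf}).

\begin{lemma}
\label{hopf}
The space $H$ is a right Hilbert space over $\K=\mathbb R$, $\mathbb C$, or $\mathbb H$, in such a way that $F_v=v\K$ for all $v\neq0$.
\end{lemma}

\begin{pf}
By Lemma \ref{fibers}, $|v|^2|\Pi_vw|^2=|w|^2|\Pi_wv|^2$. This has three consequences. First, $|v|^2\Pi_v$ is quadratic in $v$. Second, the orthogonal complement of a union of fibers is a union of fibers. So $H$ is an orthogonal sum of fibers $F_j$, and by (D) we may arrange that there are at least three summands. Third, any two fibers make a constant angle. So a fiber which is not orthogonal to $F_j$ is the graph of a multiple of an isometric embedding $F_j\to F_j^\perp$.

Fix a unit vector $v\in F_j$. For $w\perp F_j$, let $T_w$ be the map whose graph is $F_{v+w}$. It is the off-diagonal block of $|v+w|^2\Pi_{v+w}$, hence a polynomial in $w$. Its norm is $|w|$, so it is linear in $w$.

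Consequently, for $j\neq k$, the maps $F_j\to F_k$ whose graphs are fibers form a vector space $\mathcal A_{kj}$. Its nonzero elements are invertible, with inverses in $\mathcal A_{jk}$. Let $j,k,l$ be distinct, $0\neq T\in\mathcal A_{kj}$, and $T'\in\mathcal A_{lj}$. The graph of $T+T'$ is also the graph of $T^{-1}+T'T^{-1}$ over $F_k$. Hence $\mathcal A_{lj}\mathcal A_{jk}\subset\mathcal A_{lk}$.

Identify each $F_j$ with $F_1$ by an isometry in $\mathcal A_{j1}$. Then every $\mathcal A_{kj}$ contains the identity, and all of them coincide with a single real normed division algebra $\K$. By the Gelfand--Mazur theorem, $\K$ is $\mathbb R$, $\mathbb C$, or $\mathbb H$. Evaluation at a unit vector identifies $F_1$ with $\K$, acting on itself from the left. In these coordinates, the fiber through $(1,a_2,a_3,\dots)$ is $\{(x,a_2x,a_3x,\dots):x\in\K\}$. The same holds with any other index in place of $1$.
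\end{pf}

\begin{proposition}
\label{limit}
Let $N_\infty$ be the unit sphere of $\mathbb R\oplus H_p$ in the first case of Lemma \ref{dichotomy}, and the projective space of $\K\oplus H_p$ in the second. Let $o\in N_\infty$ be the point given by $(1,0)$. Then $f(\exp_pv)=\exp_ov$ defines an isometry $f$ of $M_\infty$ onto $N_\infty$.
\end{proposition}

\begin{pf}
Let $\phi(s,t)=\cos d(\exp_psv,\exp_ptw)$, where $v,w$ are unit vectors. In the first case, $d(q,x)+d(q,x^*)=\pi$ for all $q$ and $x$. So $\phi$ changes sign when either variable increases by $\pi$. By (B), it solves $\phi''+\phi=0$ in each variable. The first variation formula then gives $\phi=\cos s\cos t+\sin s\sin t\,\langle v,w\rangle$.

In the second case, choose $x$ at distance $\pi/2$ from both geodesics. Lemmas \ref{lift} and \ref{fibers}, applied at $x$, show that $\phi^2$ is a quadratic form in $(\cos s,\sin s)$, and also in $(\cos t,\sin t)$. Such a function is determined by its values and first derivatives on the two axes, together with its value at $(\pi/2,\pi/2)$. These are given by (A) and Lemma \ref{fibers}. We obtain
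\begin{align*}
\phi^2&=\cos^2s\cos^2t+2\cos s\sin s\cos t\sin t\,\langle v,w\rangle+\sin^2s\sin^2t\,|\Pi_vw|^2\\
&=|\cos s\cos t+\sin s\sin t\,\langle v,w\rangle_\K|^2.
\end{align*}
In both cases, this is the distance formula of $N_\infty$.
\end{pf}

\section{Construction of the diffeomorphism}

By (A), the isometry $f$ induces linear isometries $df_x:H_x\to T_{f(x)}N_\infty$ which intertwine the exponential maps. They also intertwine parallel transport along geodesics. Indeed, if $|v|\leq s$ and $d(x,y)\leq s$, the Jacobi equation shows that the parallel translate of $v$ from $x$ to $y$ is
\[\exp_y^{-1}(\exp_xv)-\exp_y^{-1}(x)+O(s^3),\]
with a constant that depends only on $\|R\|$ (cf. \cite{BK}, Chapter 6). It remains to divide a geodesic into segments of length $s$ and let $s\to0$.

\begin{lemma}
\label{models}
The space $N_\infty$ is the ultralimit of standard spheres or projective spaces $N_i$, with base points $o_i$, such that $T_{o_i}N_i=T_{p_i}M_i$.
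\end{lemma}

\begin{pf}
Only the cases $\K=\mathbb C$ and $\K=\mathbb H$ need an argument. Call an operator on $H_p$ \emph{internal} if it is the limit of a bounded sequence of linear operators on $T_{p_i}M_i$. Its norm is then the limit of their norms. The internal operators form a closed algebra which contains all operators of finite rank.

By the remark above, the holonomy of a geodesic polygon in $N_\infty$ based at $o$ is internal. For a loop in a projective line, the holonomy acts on the normal space of the line by a unit scalar, namely the holonomy of the Hopf bundle. Every unit scalar occurs, and loops can be approximated by polygons. Hence multiplication by any scalar is internal.

We thus obtain one or two operators on $T_{p_i}M_i$ which are skew, have square $-1$, and anticommute, all up to $o(1)$ in operator norm. Replace the first by the orthogonal polar factor $I_i$ of its skew part. If there is a second, with skew part $J_i$, replace it by the polar factor of $\frac12(J_i+I_iJ_iI_i)$. This defines $\K$-structures on $T_{p_i}M_i$ whose limit is the given one. We let $N_i$ be the projective space of $\K\oplus T_{p_i}M_i$.
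\end{pf}

We embed $N_i$ isometrically in a Euclidean space $\mathcal E_i$, either as the unit sphere or as the set of rank one projections among the Hermitian matrices. Isometries of $N_i$ extend to orthogonal maps of $\mathcal E_i$. The nearest point projection $\pi_i$ onto $N_i$ is the radial projection or the top spectral projection. It is defined on a neighborhood of fixed size, where its first two derivatives are bounded by $C$.

\begin{lemma}
\label{form}
There exist $C$-Lipschitz maps $f_i:M_i\to N_i$ with limit $f$, and $\mathcal E_i$-valued Lipschitz one-forms $\alpha_i$ on $M_i$ with $\|\nabla\alpha_i\|\leq C$ and limit $df$.
\end{lemma}

\begin{pf}
For $x\in M_i$, choose a shortest $v$ with $\exp_{p_i}v=x$, and send $x$ to $\exp_{o_i}v$. These maps have limit $f$, so they change distances by at most $\delta_i\to0$. They are $2$-Lipschitz on a maximal $\delta_i$-separated set. By \cite{LS}, a Lipschitz map from a subset of a complete manifold of nonnegative curvature into Euclidean space extends with the same Lipschitz constant. We compose such an extension with $\pi_i$ to obtain $f_i$.

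Suppose that $|v|\leq\pi$ and $d(\exp_{o_i}v,f_i(x))\leq\frac12$. Define $\alpha(x,v):T_xM_i\to T_{f_i(x)}N_i\subset\mathcal E_i$ by parallel transport as follows. Go from $x$ to $\exp_{p_i}v$ along the short geodesic, and radially back to $p_i$. Then go from $o_i$ to $f_i(x)$ along the corresponding broken geodesic in $N_i$. Since the curvature is bounded, $\alpha(x,v)$ is locally $C$-Lipschitz in $(x,v)$ for the operator norm. Its limit is $df_x$ for every choice of $v$.

It remains to choose $v$. Let $r=\mathrm{diam}\,N_i-d(o_i,f_i(x))$. Where $r\geq\frac14$, take $v=\exp_{o_i}^{-1}f_i(x)$. Where $r\leq\frac12$ and $N_i$ is a sphere, take a fixed $v$ of length $\pi$. Where $r\leq\frac12$ and $f_i(x)=[\xi_0:\xi]$ lies in a projective space, average $\alpha(x,v)$ over all $v\in\xi\K$ of length $\pi/2$. Each of these forms is locally $C$-Lipschitz. We combine them using a cutoff function of $r$.
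\end{pf}

The differential of $f_i$ need not be close to $\alpha_i$. The next proposition corrects this without any loss in the dimension. Its proof by descent through the scales was suggested by K.~Ball's approach to Lipschitz extension \cite{Ball} and by the sewing lemma of rough path theory.

\begin{proposition}
\label{smoothing}
Let $M$ be compact, with sectional curvatures in $[0,5]$ and injectivity radius at least $1$. Let $\alpha$ be a Lipschitz one-form with values in a Euclidean space $\mathcal E$, with $\|\nabla\alpha\|\leq C$. Let $\ell(x,y)$ be its integral over the short geodesic from $x$ to $y$. Suppose that $f:M\to\mathcal E$ satisfies
\[|f(y)-f(x)-\ell(x,y)|\leq\delta\qquad\text{for }d(x,y)\leq\tfrac14.\]
If $\delta\leq1/C$, there is a smooth map $F:M\to\mathcal E$ with $|F-f|+\|dF-\alpha\|\leq C\delta^{1/4}$.
\end{proposition}

\begin{pf}
We say that a map $F$ has property $(\Theta,r)$ if
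\[|F(y)-F(x)-\ell(x,y)|\leq\Theta\sqrt{d(x,y)^2+r^2}\qquad\text{for }d(x,y)\leq2\sqrt r.\]
The map $f$ has this property with $\Theta=r=\sqrt\delta$. We show how to decrease $r$.

Fix $x$. For $d(x,y)\leq\sqrt r$, put $v_y=\exp_x^{-1}y$ and $a_y=F(y)-\ell(x,y)$. By Stokes' theorem, the integral of $\alpha$ around the triangle $xyy'$ is at most $C\sqrt r\,d(y,y')$. Moreover, $d(y,y')\leq|v_y-v_{y'}|$ because the curvature is nonnegative. With $\Theta_1=\Theta+C\sqrt r$, we get
\[|a_y-a_{y'}|\leq\Theta_1\sqrt{|v_y-v_{y'}|^2+r^2}.\]
Let $(b_y)$ be an orthonormal family in an auxiliary Hilbert space. The last inequality says that $(v_y,rb_y/\sqrt2)\mapsto a_y$ is $\Theta_1$-Lipschitz. By Kirszbraun's theorem, this map extends to the origin. The value $G(x)$ at the origin satisfies
\[|F(y)-G(x)-\ell(x,y)|\leq\Theta_1\sqrt{d(x,y)^2+r^2/2}\qquad\text{for }d(x,y)\leq\sqrt r.\]

Put $F'=\frac12(F+G)$. Then $|F'-F|\leq\Theta_1r$. Since $\ell$ is antisymmetric, $|F'(y)-F'(x)-\ell(x,y)|$ obeys the bound just displayed. For $\sqrt r<d=d(x,y)\leq2\sqrt r$, we pass through the midpoint and obtain the bound $\Theta_1\sqrt{d^2+2r^2}\leq(1+r)\Theta_1d$. Thus $F'$ has property $((1+r)\Theta_1,r/\sqrt2)$.

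Iteration gives maps $F_j$ with property $(C\delta^{1/4},r_j)$, where $r_j=2^{-j/2}\sqrt\delta$. They converge to a map $F$ with $|F-F_j|\leq C\delta^{1/4}r_j$. For nearby points $x,y$, choose $j$ with $r_j$ comparable to $d(x,y)$. This gives $|F(y)-F(x)-\ell(x,y)|\leq C\delta^{1/4}d(x,y)$. So $F$ is Lipschitz, and $\|dF-\alpha\|\leq C\delta^{1/4}$ almost everywhere. Since $\alpha$ is continuous, it remains to mollify $F$ at a sufficiently small scale, which may depend on $M$.
\end{pf}

\begin{lemma}
\label{groups}
There are homomorphisms $\sigma_i:\Gamma_i\to\mathrm{Isom}(N_i)$ such that $d(f_i(\gamma x),\sigma_i(\gamma)f_i(x))\to0$, uniformly in $x$ and $\gamma$.
\end{lemma}

\begin{pf}
Let $\gamma$ be the limit of a sequence $\gamma_i\in\Gamma_i$. We first show that $f\gamma f^{-1}$ is a limit of isometries of $N_i$. After composing with such a limit, we may assume that it fixes $o$. By Lemma \ref{form}, its differential at $o$ is an internal orthogonal operator $A=\lim A_i$. For a sphere, we take the polar factors of the $A_i$. For a projective space, $A$ permutes the $\K$-lines, so it is semilinear with respect to an automorphism of $\K$. Every such automorphism is realized by isometries of $N_i$ fixing $o_i$, so we may assume that $A$ is $\K$-linear. We then average $A_i$ over conjugation by unit scalars and take polar factors.

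We thus obtain maps $\sigma=\sigma_i$ with the required approximation property, which are homomorphisms up to $o(1)$. We correct them by the method of Grove, Karcher, and Ruh \cite{GKR}. Give the Killing fields of $N_i$ the supremum norm. Up to a factor $C$, this is the operator norm on skew-Hermitian matrices, taken modulo the center if $\K=\mathbb C$. By the spectral theorem, an isometry of small displacement is the exponential of a unique small Killing field, and the Campbell--Hausdorff estimate holds with constants independent of $n$.

Write $\sigma(\gamma\gamma')=\exp(\omega(\gamma,\gamma'))\sigma(\gamma)\sigma(\gamma')$, where $\|\omega\|\leq\delta=o(1)$. Let $b(\gamma)$ be the mean of $\omega(\gamma,\cdot)$ over the finite group $\Gamma_i$. Associativity gives
\[b(\gamma\gamma')+\omega(\gamma,\gamma')=b(\gamma)+\mathrm{Ad}_{\sigma(\gamma)}b(\gamma')+O(\delta^2).\]
Replacing $\sigma(\gamma)$ by $\exp(b(\gamma))\sigma(\gamma)$ therefore reduces the defect to $C\delta^2$. Iteration yields a homomorphism within $C\delta$ of $\sigma$.
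\end{pf}

\noindent\textbf{Proof of Theorem \ref{rigidity}.}
The forms $\alpha_i$ are equicontinuous and have limit $df$. Hence Proposition \ref{smoothing} applies to $(f_i,\alpha_i)$ with $\delta=o(1)$, and gives smooth maps $F_i$. Differentiating the limiting identity in Lemma \ref{groups}, we see that $\|\sigma_i(\gamma)^{-1}\gamma^*\alpha_i-\alpha_i\|\to0$, uniformly in $\gamma$. Therefore the equivariant map
\[G_i=\pi_i\Big(\frac1{|\Gamma_i|}\sum_{\gamma\in\Gamma_i}\sigma_i(\gamma)^{-1}F_i\circ\gamma\Big):M_i\to N_i\]
satisfies $|G_i-f_i|+\|dG_i-\alpha_i\|\to0$.

So $G_i$ is a covering map whose differential is almost isometric. Two points with the same image have distance $o(1)$. The short geodesic between them maps to a contractible loop, so the points coincide. Thus, for some $i$, the map $G_i$ is an equivariant diffeomorphism. The standard metric of $N_i$ then descends to $M_i/\Gamma_i$, contrary to the choice of the sequence. \qed\medskip

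\noindent\textbf{Proof of Theorem \ref{main}.}
Theorems \ref{flow} and \ref{rigidity} prove the result for all $n\geq n_0$ with a single $\varepsilon$. For each of the finitely many remaining dimensions we follow \cite{PT}. Suppose that there are counterexamples with $\varepsilon_i\to0$. It is shown in \cite{PT} that, given a lower bound for the injectivity radius, a subsequence of the Ricci flows converges smoothly for small $t>0$. The limit has positive sectional curvature and nonnegative complex sectional curvature.

If $n$ is odd, we apply this to the universal covers, using \cite{AM1}. By Berger's holonomy theorem, the limit has holonomy $SO(n)$. By Section 4 of \cite{BS2}, it then has positive complex sectional curvature. The same holds for the approximating flows, so the counterexamples are space forms by \cite{BS1}.

If $n$ is even, the theorems of Synge and Klingenberg bound the injectivity radii of the counterexamples themselves. By Theorem 2 of \cite{BS2}, the limit is diffeomorphic to a spherical space form, or is locally symmetric, or is covered by a K\"ahler manifold biholomorphic to $\mathbb{CP}^{n/2}$. In the last case, the deck group preserves the K\"ahler form up to sign. It is thus a finite group of holomorphic or antiholomorphic maps, and it preserves a Fubini--Study metric. In every case we reach a contradiction. \qed

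\begin{thebibliography}{99}
\bibitem{AM1} U.~Abresch and W.~Meyer, \emph{Pinching below $1/4$, injectivity radius, and conjugate radius}, J. Differential Geom. 40 (1994), 643--691.
\bibitem{AM2} U.~Abresch and W.~Meyer, \emph{A sphere theorem with a pinching constant below $1/4$}, J. Differential Geom. 44 (1996), 214--261.
\bibitem{Ball} K.~Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. 2 (1992), 137--172.
\bibitem{Berger1} M.~Berger, \emph{Les vari\'et\'es riemanniennes $(1/4)$-pinc\'ees}, Ann. Scuola Norm. Sup. Pisa 14 (1960), 161--170.
\bibitem{Berger2} M.~Berger, \emph{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}, Ann. Inst. Fourier 33 (1983), 135--150.
\bibitem{BW} C.~B\"ohm and B.~Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008), 1079--1097.
\bibitem{Brendle} S.~Brendle, \emph{A general convergence result for the Ricci flow in higher dimensions}, Duke Math. J. 145 (2008), 585--601.
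\bibitem{BS1} S.~Brendle and R.~Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009), 287--307.
\bibitem{BS2} S.~Brendle and R.~Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008), 1--13.
\bibitem{BS3} S.~Brendle and R.~Schoen, \emph{Sphere theorems in geometry}, arXiv:0904.2604.
\bibitem{BT} S.~Brendle and R.~Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.
\bibitem{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).
\bibitem{DT} C.~De Lellis and P.~Topping, \emph{Almost-Schur lemma}, Calc. Var. Partial Differential Equations 43 (2012), 347--354.
\bibitem{Ge} J.~Ge, \emph{Sharp Weitzenb\"ock and PIC2 estimates from sectional-scalar curvature pinching}, arXiv:2607.18216.
\bibitem{GG} D.~Gromoll and K.~Grove, \emph{A generalization of Berger's rigidity theorem for positively curved manifolds}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 227--239.
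\bibitem{GKR} K.~Grove, H.~Karcher, and E.~Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems}, Math. Ann. 211 (1974), 7--21.
\bibitem{Hamilton} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.
\bibitem{Klingenberg} W.~Klingenberg, \emph{\"Uber Riemannsche Mannigfaltigkeiten mit positiver Kr\"ummung}, Comment. Math. Helv. 35 (1961), 47--54.
\bibitem{LS} U.~Lang and V.~Schroeder, \emph{Kirszbraun's theorem and metric spaces of bounded curvature}, Geom. Funct. Anal. 7 (1997), 535--560.
\bibitem{NW} L.~Ni and B.~Wilking, \emph{Manifolds with $1/4$-pinched flag curvature}, Geom. Funct. Anal. 20 (2010), 571--591.
\bibitem{NiWolfson} L.~Ni and J.~Wolfson, \emph{Positive complex sectional curvature, Ricci flow and the differential sphere theorem}, arXiv:0706.0332.
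\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{PT} P.~Petersen and T.~Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009), 2437--2440.
\bibitem{Wilking} B.~Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. 679 (2013), 223--247.
\bibitem{Wolf} J.~Wolf, \emph{Geodesic spheres in Grassmann manifolds}, Illinois J. Math. 7 (1963), 425--446.
\end{thebibliography}

\end{document}
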